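\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\cc}{{\bf C}}
\newcommand{\pp}{{\bf P}}
\newcommand{\oo}{{\mathcal O}}
\newcommand{\ii}{{\mathcal I}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\ra}{\rightarrow}
\newcommand{\mult}{{\rm mult}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1}\quad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\setcounter{section}{-1}
\title{Seshadri constants outside codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We prove a lower bound for the Seshadri constants of an ample line bundle which holds away from a closed subset of codimension two, and not only at a very general point.

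\begin{definition}
Let $A$ be a nef line bundle on a projective variety $X$ and let $x$ be a smooth point. The Seshadri constant of $A$ at $x$ is
$$
\epsilon(x,A)=\inf_{C\ni x}\frac{A\cdot C}{\mult_x(C)},
$$
where $C$ ranges over the curves in $X$ which contain $x$.
\end{definition}

For $A$ ample on a smooth surface, Ein and Lazarsfeld \cite{el} showed that $\epsilon(x,A)\geq 1$ off a countable set. In dimension $d$ the same bound is conjectured at a very general point $\eta$, and Ein, K\"uchle, and Lazarsfeld \cite{ekl} proved $\epsilon(\eta,A)\geq 1/d$. Nakamaye \cite{N} raised this to $1/2$ for three--folds (see also \cite{cn}) and to
$$
\epsilon(\eta,A)>\frac{3d+1}{3d^2}
$$
for $d\geq 4$. Balla\"y \cite{B}, using the successive minima of Ambro and Ito \cite{ai}, obtained $(d+1)^{1/d-1}$. These general bounds are all asymptotic to $1/d$. Unlike the theorem on surfaces, they also allow the exceptional set to contain divisors, and \cite{N} identifies this as the chief obstacle to extending its three--fold argument.

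We enlarge the constant and at the same time remove the divisors. In dimension three we obtain the conjectured value as soon as $A^3\geq 6$:

\begin{theorem}\label{three}
Let $X$ be a smooth projective three--fold. There is a countable union of curves in $X$ outside of which
$$
\epsilon(x,A)\geq \min\left\{1,\ \left(A^3/6\right)^{1/3}\right\}
$$
for every ample line bundle $A$.
\end{theorem}

Our main result holds in every dimension:

\begin{theorem}\label{main}
Let $A$ be an ample line bundle on a projective variety $X$ of dimension $d\geq 2$. Then
$$
\epsilon(x,A)>\frac{1}{\sqrt[d]{d!}}
$$
at every smooth point $x$ outside a Zariski closed subset of codimension at least two.
\end{theorem}

The constant is asymptotic to $e/d$. It exceeds that of \cite{B} for all $d\geq 2$, because $d!<(d+1)^{d-1}$. For $d=4$ it is more than $0.45$, while the bounds of \cite{N} and \cite{B} are below $0.28$ and $0.30$.

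The codimension is optimal, whatever positive constant is used. Miranda \cite[Example 5.2.1]{L} has constructed polarized surfaces $S$ with arbitrarily small Seshadri constant at a point $s$, and on $S\times\pp^{d-2}$ the constant is then small along $\{s\}\times \pp^{d-2}$.

Theorem \ref{main} comes from a stronger statement, in which no generality at all is required of the point. It is enough that the curve be general somewhere.

\begin{theorem}\label{curves}
Let $A$ be a nef and big line bundle on a projective variety $X$ of dimension $d\geq 1$.
\begin{itemize}
\item[(a)] If a curve $C$ contains a very general point of $X$, then
$$
\mult_x(C)\leq \sqrt[d]{d!}\;(A\cdot C)
$$
at every point $x\in C$ where $X$ is smooth.
\item[(b)] Let $0<c<1/\sqrt[d]{d!}$. One proper closed subset of $X$ contains all curves $C$ such that $A\cdot C\leq c\,\mult_x(C)$ at some point $x\in C$ where $X$ is smooth.
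\end{itemize}
\end{theorem}

As in \cite{ekl} and \cite{N}, we put the offending curves in a family and count jets. However, we do not differentiate. We reduce modulo a large prime $p$ and count jets modulo the $p$--th powers of the local coordinates. Vanishing of such a jet passes without loss from the singular point of a curve to its general point. A semicontinuity argument then gives the reverse implication, and this is why the position of the singular point does not matter.

Jets of this kind were brought into the study of Seshadri constants by Musta\c{t}\u{a} and Schwede \cite{ms}, who ask when global sections surject onto them. We ask when they inject. We also use the quotient of a variety by chains of subvarieties, due to Campana \cite{C} and Koll\'ar \cite[IV.4]{K}.

We do not prove the conjectured bound $1$ in general. The limit of the method is explained at the end of \S 3.

\medskip
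\noindent
{\bf Notation and Conventions}

\begin{itemize}
\item Varieties and curves are reduced and irreducible. The ground field is $\cc$ unless we say otherwise.
\item A subset of a variety is {\em thin} if it is a countable union of proper closed subvarieties. A very general point is one outside a suitable thin set.
\item The maximal ideal of a point $x$ is $m_x$. In characteristic $p$, we write $I^{[p]}$ for the ideal generated by the $p$--th powers of the elements of an ideal $I$.
\item The diagonal of $X\times X$ is $\Delta$.
\item Finitely many complex varieties, maps, and line bundles can be defined over a finitely generated subring $\Lambda\subset\cc$. A {\em general reduction} is their geometric fibre over a closed point in a sufficiently small dense open subset of ${\rm Spec}\,\Lambda$. It preserves integrality, dimension, smoothness, flatness, dominance, and degrees. Every sufficiently large prime is the characteristic of a general reduction.
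\end{itemize}

\section{Covering families and the three--fold case}

We first recall why \cite{ekl} needs a very general point. Starting with a curve $C_\eta$ of high multiplicity at $\eta$, one attaches a similar curve at a general point of $C_\eta$, and so on. Suppose instead that such curves are known only at the points of a divisor, and that they leave this divisor. Then there is nothing to attach. But in that case the curves sweep out $X$, and this is the only property we will use.

\begin{definition}\label{fam}
Let $X$ be a smooth projective variety. A family of multiplicity $m\geq 1$ on $X$ consists of a smooth variety $T$, a smooth projective morphism $\pi:\CC\ra T$ whose fibres are curves, and morphisms
$$
u:\CC\ra X,\qquad \phi:T\ra X.
$$
We require that $u$ map each fibre $\pi^{-1}(t)$ birationally onto a curve $C_t$, and that the subscheme
$$
\Sigma=(u,\phi\circ\pi)^{-1}(\Delta)\subset\CC
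$$
be finite and flat of degree $m$ over $T$. The family is covering if $u$ is dominant.
\end{definition}

Thus $\Sigma$ is a relative Cartier divisor. Its fibre over $t$ is cut out by $m_{\phi(t)}$ on the normalization of $C_t$, so $m=\mult_{\phi(t)}(C_t)$. The map $\phi$ is arbitrary and may even be constant.

The pairs $(C,x)$ with $x\in C\subset X$ are parametrized by countably many varieties. Over a dense open subset of each, normalizing the total space gives a family as above, by generic smoothness and generic flatness. By noetherian induction, there are countably many families such that every pair occurs as some $(C_t,\phi(t))$. Let $B(X)$ be the union of the sets $\overline{u(\CC)}$ over those of these families which are not covering. This set is thin, and if $C\not\subset B(X)$ then $(C,x)$ belongs to a covering family for every $x\in C$.

When $X$ is singular, fix a resolution $X'\ra X$ which is an isomorphism over the smooth locus. Let $B(X)$ be the union of the singular locus and the image of $B(X')$. The last assertion then holds for the strict transform of $C$, provided $X$ is smooth at $x$.

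\begin{lemma}\label{codim}
Let $X$ be a projective variety of dimension at least two. There is a countable union $B_2(X)$ of subvarieties of codimension at least two with the following property. If $C$ is a curve through a point $x\notin B_2(X)$, then either $C\not\subset B(X)$, or $C$ lies on a prime divisor $D$ which is smooth at $x$ and $C\not\subset B(D)$.
\end{lemma}

\pf{Lemma \ref{codim}}
Write $B(X)$ as a union of distinct subvarieties $D_1,D_2,\ldots$. Let $B_2(X)$ be the union of the $D_i$ of codimension at least two, the intersections $D_i\cap D_j$ with $i\neq j$, and the sets $B(D_i)$ for those $D_i$ which are divisors. If $C\subset B(X)$ then $C\subset D_i$ for some $i$, as $\cc$ is uncountable. Since $x\notin B_2(X)$, this $D_i$ is a divisor and $x\notin B(D_i)$. In particular $D_i$ is smooth at $x$ and $C\not\subset B(D_i)$.

\medskip
All of our theorems rest on the following volume estimate, which is proved in \S 2.

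\begin{proposition}\label{key}
Let $\{C_t\}$ be a covering family of multiplicity $m$ on a smooth projective variety $X$, and let $N\subset X$ be thin. There are a smooth projective variety $V$ of dimension $k\geq 1$ and a morphism $\nu:V\ra X$, birational onto a subvariety not contained in $N$, such that:
\begin{itemize}
\item[(i)] $V$ has a covering family of multiplicity $m$ whose members map birationally to curves $C_t$;
\item[(ii)] every nef line bundle $A$ on $X$ satisfies
$$
(\nu^\ast A)^k\leq k!\left(\frac{A\cdot C_t}{m}\right)^k.
$$
\end{itemize}
\end{proposition}

\pf{Theorem \ref{three}}
Let $C$ be a curve through $x\notin B_2(X)$. Put $a=A\cdot C\geq 1$ and $m=\mult_x(C)$. We may assume $m\geq 2$. By Lemma \ref{codim}, the pair $(C,x)$ belongs to a covering family of multiplicity $m$, either on $X$ or on a resolution of a surface in $X$. Take $V$ as in Proposition \ref{key}. The pull--back $A_V$ of $A$ to $V$ is nef and big.

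We cannot have $k=1$, since a smooth curve has no point of multiplicity $m$. If $k=2$, we use \cite[Corollary 1.2]{el}: on a smooth surface, the members $C'$ of a non--constant family of curves, each with a point of multiplicity at least $m$, satisfy $(C')^2\geq m(m-1)$. The Hodge index theorem gives
$$
a^2\geq A_V^2\cdot m(m-1)>(m-1)^2,
$$
so $a\geq m$. If $k=3$, then $V\ra X$ is birational and (ii) reads $A^3\leq 6(a/m)^3$. In both cases $a/m$ satisfies the asserted bound.

\section{Counting jets in positive characteristic}

Definition \ref{fam} makes sense over any algebraically closed field. Given a covering family, let $Z\subset X$ be the closure of $\phi(T)$.

\begin{definition}
A first integral of a covering family is a rational function on $X$ which is constant on the general curve $C_t$ and is regular at the generic point of $Z$.
\end{definition}

A non--constant first integral will allow us to lower the dimension. When there is none, we can count.

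\begin{lemma}\label{count}
Let $X$ be a smooth projective variety of dimension $d$ over an algebraically closed field of characteristic $p>0$. Consider a covering family of multiplicity $m$ such that $u$ is smooth at a general point and all first integrals are constant. If $L$ is a line bundle on $X$ and $u^\ast L$ has degree less than $mp$ on the fibres of $\pi$, then
$$
h^0(X,L)\leq p^d.
$$
\end{lemma}

\pf{Lemma \ref{count}}
Put $H=H^0(X,L)$, and for $y\in X$ let
$$
K_y=\ker\left(H\ra L\otimes\oo_X/m_y^{[p]}\right).
$$
The target is the fibre at $y$ of the vector bundle
$$
\pr_{1\ast}\left(\pr_2^\ast L\otimes \oo_{X\times X}/\ii_\Delta^{[p]}\right),
$$
which has rank $p^d$, and evaluation is a bundle map from $H\otimes \oo_X$ to it. Hence $\dim K_y$ takes its minimal value $r$ exactly on a dense open set $U$, and $y\mapsto K_y$ is a morphism $\Phi$ from $U$ to the Grassmannian of $r$--planes in $H$. It suffices to show that $r=0$.

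Let $c\in\CC$ be a point where $u$ is smooth, and set $t=\pi(c)$, $x=\phi(t)$, and $y=u(c)$. We claim that
$$
K_x\subset K_y. \eqno(\ast)
$$
Let $R=\oo_{T,t}/m_t^{[p]}$ and let $\CC_R$ be the fibre of $\pi$ over ${\rm Spec}\,R$. Choose local coordinates $z_1,\ldots,z_d$ centred at $x$. Near a point of $\Sigma$ lying over $t$ we have
$$
(u^\ast z_j)^p=(u^\ast z_j-\pi^\ast\phi^\ast z_j)^p+(\pi^\ast\phi^\ast z_j)^p.
$$
The first term on the right lies in $\ii_\Sigma^p$, and the second is zero on $\CC_R$. So for $s\in K_x$, the restriction of $u^\ast s$ to $\CC_R$ is a section of $u^\ast L(-p\Sigma)|_{\CC_R}$. A composition series of $R$ filters this sheaf by copies of its restriction to $\pi^{-1}(t)$. That restriction has negative degree, so $u^\ast s$ vanishes on $\CC_R$.

In particular, after trivializing $L$ at $y$, we have
$$
u^\ast s\in m_t^{[p]}\oo_{\CC,c}\subset m_c^{[p]}.
$$
As $u$ is smooth at $c$, local coordinates at $y$ pull back to part of a coordinate system at $c$. The map $\oo_{X,y}/m_y^{[p]}\ra\oo_{\CC,c}/m_c^{[p]}$ is therefore injective. Thus $s\in K_y$, which proves $(\ast)$.

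Now take $c$ general, so that $y\in U$. Then $\dim K_x\geq r=\dim K_y$, and $(\ast)$ must be an equality. Consequently $x\in U$ and
$$
\Phi(\phi(\pi(c)))=\Phi(u(c)).
$$
Choose an affine chart of the Grassmannian which meets $\Phi(U)$. The last identity shows that its coordinate functions pull back to first integrals. These are constant, so $\Phi$ is constant. A section in the common space $K_y$ then vanishes at every point of $U$ and is zero. Hence $r=0$.

\medskip
To apply Lemma \ref{count} we must know that reduction creates no first integrals.

\begin{lemma}\label{red}
If a covering family on a smooth complex projective variety has only constant first integrals, then so does its general reduction.
\end{lemma}

We postpone the proof of Lemma \ref{red} and first deduce the volume estimate.

\pf{Proposition \ref{key}}
We use induction on $d=\dim X$. Suppose first that all first integrals are constant, as is the case when $d=1$. We show that $V=X$ works. By homogeneity and continuity it is enough to prove (ii) for $A$ ample.

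Put $a=A\cdot C_t$. For each large prime $p$ choose a general reduction $(X_p,A_p)$ of characteristic $p$, together with the reduction of the family. The map $u$ is generically smooth over $\cc$, so it remains so. Let $n$ be the largest integer with $na<mp$. Semicontinuity and Lemmas \ref{count} and \ref{red} give
$$
h^0(X,nA)\leq h^0(X_p,nA_p)\leq p^d.
$$
As $p\ra\infty$ we have $p/n\ra a/m$ and $h^0(X,nA)/n^d\ra A^d/d!$. This proves (ii).

Suppose now that $f$ is a non--constant first integral, and let $X^0$ be the open set where $f$ is regular. Shrink $T$ so that $\phi(T)\subset X^0$. On $\CC^0=u^{-1}(X^0)$ we then have
$$
f\circ u=f\circ\phi\circ\pi.
$$
Choose a very general point $c\in\CC^0$ and put $\lambda=f(u(c))$. Then $u(c)\notin N$, the map $u$ is smooth at $c$, and the level sets $f^{-1}(\lambda)\subset X^0$ and $(f\circ\phi)^{-1}(\lambda)\subset T$ are smooth. Let $D$ and $T'$ be their components through $u(c)$ and $\pi(c)$ respectively, and put $\CC'=\pi^{-1}(T')$.

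The irreducible set $\CC'\cap\CC^0$ maps into $D$, and in particular $\phi(T')\subset D$. It dominates $D$, because it agrees with $u^{-1}(D)$ near $c$. Let $X'$ be a resolution of the closure of $D$ which is an isomorphism over $D$. The rational map $\CC'\dashrightarrow X'$ is defined outside codimension two, so it is a morphism after shrinking $T'$. Since $\phi(T')\subset D$, the resulting subscheme $\Sigma$ is the restriction of the original one.

We thus have a covering family of multiplicity $m$ on $X'$. The preimage of $N$ in $X'$ is thin and $\dim X'=d-1$, so the inductive hypothesis completes the proof.

\medskip
For Lemma \ref{red} we need the quotient construction of \cite{C} and \cite[IV.4]{K}. We give the proof in order to show that it survives reduction.

\begin{lemma}\label{quot}
Let $Y$ be a projective variety and $\WW$ a smooth variety. Let $v:\WW\ra Y$ and $\psi:\WW\ra S$ be smooth morphisms, where $\psi$ has irreducible fibres. Call the images in $Y$ of these fibres the members. There is a dominant rational map $\tau:Y\dashrightarrow Y'$ which contracts the general member and has the following property. In a general reduction, every rational function on $Y$ which is constant on the general member is pulled back from $Y'$.
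\end{lemma}

\pf{Lemma \ref{quot}}
Let $P_1=\WW\times_S\WW$, which maps to $Y$ in two ways. The fibre product
$$
P_n=P_1\times_Y\cdots\times_Y P_1
$$
parametrizes chains with $n$ links. It is smooth, and so are its projections to the factors. For a component $Q$ of $P_n$, let $R(Q)\subset Y\times Y$ be the closure of the set of pairs of endpoints of the chains in $Q$.

The map $P_{n+1}\ra P_n\times_Y\WW$ which forgets the last point is smooth with irreducible fibres. It has a section, given by making the last link trivial. It follows that $R(Q)\supset R(Q')$ whenever $Q'$ is the component obtained from $Q$ by deleting the last link. The same holds for the first link.

Given components $Q_1$ and $Q_2$, the product $Q_1\times_YQ_2$ is non--empty, since both have open image in $Y$. Any component $Q$ of this product satisfies $R(Q)\supset R(Q_1)\cup R(Q_2)$. Hence if $R=R(P)$ has maximal dimension among all the $R(Q)$, it contains the endpoints of every chain. In particular $R$ is symmetric and contains the diagonal.

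Write $R_y\subset Y$ for the fibre of $R$ over $y$. A general pair $(y,y')\in R$ is joined by a chain, and a dense subset of $R_{y'}$ is joined to $y'$ by chains. So $R_{y'}\subset R_y$, and equality holds by symmetry. Over a dense open set $Y^0$ the $R_y$ are reduced and form a flat family. Let $\tau$ be the resulting map to the Hilbert scheme, let $Y'$ be the closure of its image, and shrink $Y^0$ so that $\tau:Y^0\ra Y'$ is smooth. Since $y'\in R_{y'}$, we find
$$
Y^0\times_{Y'}Y^0=R\cap(Y^0\times Y^0).
$$
Thus $\tau$ contracts the general member.

In a general reduction $P$ still dominates $R$ and each factor $P_1$, and the displayed equality persists. Suppose that $g$ is constant on the general member. Then $g$ takes equal values at the two ends of each link of a general chain in $P$. Hence $g\circ\pr_1=g\circ\pr_2$ on the variety $Y^0\times_{Y'}Y^0$. If $F'\subset F$ are the function fields of the reductions of $Y'$ and $Y$, this says that $g\otimes 1=1\otimes g$ in $F\otimes_{F'}F$. Therefore $g\in F'$.

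\pf{Lemma \ref{red}}
Consider dominant rational maps $\rho:X\dashrightarrow Y$, with $Y$ projective, having two properties:
\begin{itemize}
\item[(1)] $\rho$ contracts the general curve $C_t$;
\item[(2)] in a general reduction, every first integral is pulled back from $Y$.
\end{itemize}
Lemma \ref{quot}, applied to the open subset of $\CC$ where $u$ is smooth, provides such a map. Choose one with $\dim Y$ minimal. We must show that $Y$ is a point. Since the family is covering, $t\mapsto\rho(C_t)$ is a dominant rational map from $T$ to $Y$.

Suppose that $\rho$ is defined at the generic point of $Z$. Then $\rho(\phi(t))=\rho(C_t)$ for general $t$, so $Z$ dominates $Y$. Every rational function on $Y$ therefore pulls back to a first integral over $\cc$, and $Y$ is a point by hypothesis.

It remains to exclude the possibility that $Z$ lies in the indeterminacy locus of $\rho$. Let $\Gamma\subset X\times Y$ be the closure of the graph. By Zariski's main theorem, the fibre of $\Gamma$ over each point of $Z$ is connected of positive dimension, so it has no isolated points. For general $t$ we have $C_t\times\{\rho(C_t)\}\subset\Gamma$. Thus the point $(\phi(t),\rho(C_t))$ lies on a curve in the fibre over $\phi(t)$.

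One irreducible component $G$ of $\Gamma\cap(Z\times Y)$ contains such a curve for a dense set of $t$. Then $G$ dominates both $Z$ and $Y$, and the general fibre of $G\ra Z$ has positive dimension. Let $S$ be a variety whose function field is the algebraic closure of $\cc(Z)$ in $\cc(G)$. A suitable dense open set $\WW\subset G$, with its maps to $Y$ and $S$, satisfies the hypotheses of Lemma \ref{quot}. The members have positive dimension, so the resulting map $\tau:Y\dashrightarrow Y'$ has $\dim Y'<\dim Y$.

Now pass to a general reduction and let $f$ be a first integral. By (2) we can write $f=g\circ\rho$, so that
$$
f\circ\pr_1=g\circ\pr_2\quad\mbox{on }\Gamma.
$$
Both sides are regular at the generic point of $G$, because $G$ dominates $Z$ and $Y$. The identity therefore holds on $G$, and it shows that $g$ is constant on the general member. By Lemma \ref{quot}, $g$ is pulled back from $Y'$. Thus $\tau\circ\rho$ satisfies (1) and (2), contrary to the minimality of $\dim Y$.

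\section{The general case}

Write $c_d=1/\sqrt[d]{d!}$. This sequence decreases with $d$.

\pf{Theorem \ref{curves}}
Passing to the resolution fixed in \S 1, we may assume that $X$ is smooth. By Kodaira's lemma there is a proper closed subset $N\subset X$ such that $A$ is big on every subvariety not contained in $N$.

For (a), let $C\not\subset B(X)$ and $x\in C$. The pair $(C,x)$ belongs to a covering family of multiplicity $m=\mult_x(C)$. In Proposition \ref{key} the number $(\nu^\ast A)^k$ is then a positive integer, so
$$
\frac{A\cdot C}{m}\geq c_k\geq c_d.
$$

For (b), call a pair $(C,x)$ with $x\in C$ bad if $A\cdot C\leq c\,\mult_x(C)$. Suppose that the curves occurring in bad pairs are Zariski dense in $X$. Take the closure in $X\times X$ of the union of the corresponding curves $\{x\}\times C$. It has an irreducible component $M$ which dominates the second factor, and those of the curves which lie in $M$ are dense in $M$.

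Let $M'\ra M$ be a resolution on which $\ii_\Delta$ becomes an invertible ideal $\oo(-E)$. Let $h:M'\ra \pr_1(M)$ be the first projection, and write $A$ also for its pull--back from the second factor. If a curve in $h^{-1}(x)$ maps birationally onto $C\subset X$, its intersection number with $E$ is $\mult_x(C)$.

Fix rational numbers $\alpha$ and $\beta$ with $c<\alpha<\beta<c_d$, and let $W$ be a component of a very general fibre of $h$. Then $W$ is smooth of positive dimension, and it maps birationally onto a subvariety of $X$ not contained in $B(X)\cup N$. By (a), the divisor $A-\beta E$ has non--negative degree on a very general member of any family of curves which covers $W$. By \cite[Theorem 0.2]{bdpp}, a divisor with this property is pseudo--effective. Since $A$ is big on $W$, it follows that $A-\alpha E$ is big on $W$.

As the fibre is very general, $h_\ast\oo(n(A-\alpha E))\neq 0$ for some sufficiently divisible $n>0$. Hence $n(A-\alpha E)+h^\ast H$ has a non--zero section when $H$ is sufficiently ample on $\pr_1(M)$. This line bundle has negative degree on the strict transform of $\{x\}\times C$ whenever $(C,x)$ is bad. The section therefore vanishes on a dense subset of $M'$, a contradiction.

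\pf{Theorem \ref{main}}
Let $x\notin B_2(X)$ be a smooth point and $C$ a curve through $x$. By Lemma \ref{codim}, the proof of Theorem \ref{curves}(a) applies to $(C,x)$ either on $X$ or on a prime divisor. Since $c_{d-1}>c_d$, we obtain $\epsilon(x,A)\geq c_d$.

Equality is impossible. By \cite[Proposition 5.1.9]{L} there is a subvariety $W\ni x$, of some dimension $j\geq 1$, with
$$
\epsilon(x,A)^j=\frac{A^j\cdot W}{\mult_x(W)}.
$$
If $j=d$ then $\epsilon(x,A)\geq 1>c_d$. If $j<d$ then $c_d^{\,j}$ is irrational, because by Bertrand's postulate some prime divides $d!$ exactly once.

Finally, $\epsilon(x,A)>c_d$ holds precisely when, for some rational $r>c_d$, the pull--back of $A$ minus $r$ times the exceptional divisor is ample on the blow--up at $x$. Ampleness is open in families, so the points where the inequality fails form a closed subset of the smooth locus of $X$. This subset lies in $B_2(X)$, a countable union of subvarieties of codimension at least two. Hence each of its components has codimension at least two, and its closure is the required set.

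\medskip
The argument for Theorem \ref{three} also applies in dimension $d$. It gives $\epsilon(x,A)\geq 1$ at every smooth point outside $B_2(X)$, provided that $A$ is ample and $A^k\cdot V\geq k!$ for all subvarieties $V$ of dimension $k\geq 3$.

On the other hand, a finer count cannot remove the factorial. Let $(J,\Theta)$ be the Jacobian of a hyperelliptic curve of genus $d$ with involution $\iota$. The image $C$ of the map $z\mapsto\oo(z-\iota z)$ has $\Theta\cdot C=4d$ and multiplicity $m=2d+2$ at the origin (compare \cite{L2}). Since $C$ generates $J$, its translates form a covering family with only constant first integrals, and
$$
\Theta^d=d!>\frac{d!}{2^d}\left(\frac{\Theta\cdot C}{m}\right)^d.
$$
So the volume estimate of \S 2 is sharp up to a factor $2^d$, which corresponds to a factor $2$ in Theorem \ref{main}. To reach a bound independent of $d$ along these lines, one would have to use the integrality of $A$ in some way other than through the inequality $A^d\geq 1$.

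\end{document}
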